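\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\para}[1]{\medskip\refstepcounter{equation}\noindent
  \textbf{\theequation\quad #1}\quad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Eoo}{$\mathrm E_\infty$}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\bgl}{\mathrm{bgl}_1}
\newcommand{\g}{\mathfrak g}
\newcommand{\tc}{\tilde c}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cre}{cr}

\title{\Eoo\ endomorphisms of complex cobordism\\
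and the units of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the \Eoo\ endomorphisms of the complex cobordism spectrum $MU$.
After completion at any prime $p$, their homotopy classes are the measures of
total mass one on $\Z_p^\times$. Integrally, the only automorphisms are the
identity and complex conjugation. The proof rests on two general theorems.
First, over the spherical Witt vectors of $\overline\F_p$, the Thom spectrum
functor is fully faithful on a class that includes $MU$, $MSU$,
$MU\langle6\rangle$ and $MSp$. Second, the spectrum of units of these Witt
vectors is the sum of the Teichm\"uller units, a free spectrum and an
image-of-$J$ spectrum. It follows that the additive and multiplicative
cokernels of $J$ are equivalent as infinite loop spaces, at every prime.
\end{abstract}

\section{Introduction}

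\para{Algebraic motivations and statement of results}
A coordinate on a formal group can be pushed along an isogeny by taking its
norm. When the formal group comes from an \Eoo\ ring, power operations supply a
second coordinate on the quotient. The given coordinate is
\emph{norm-coherent} if the two agree, and this is Ando's criterion for a
complex orientation to be $\mathrm H_\infty$ \cite{Ando,AHS}. On a Lubin--Tate
deformation such coordinates are plentiful: by Ando and Zhu \cite{Ando,Zhu},
each coordinate on the special fiber has exactly one norm-coherent lift. Zhu
asked about \Eoo\ refinements. For targets of bounded height these are studied
in \cite{HLaw,Bal,Sen,BSY}.

We treat the universal formal group, where all heights occur at once. Its
\Eoo\ orientations are the \Eoo\ endomorphisms of $MU$. By Yoneda's lemma,
these are all the natural operations on \Eoo\ complex orientations.

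Let $t\in MU^2(\mathbb{CP}^\infty)$ be the tautological coordinate and $s$ its
logarithm. Write $\log(t/s)=\sum_{n\ge1}\gamma_ns^n$, so that
$\pi_*MU\otimes\Q=\Q[\gamma_1,\gamma_2,\dots]$. For a measure
$\mu\in\Z_p[[\Z_p^\times]]$ with moments $\lambda_n=\int a^n\,d\mu(a)$, put
\[
 t_\mu=s\cdot\exp\Big(\sum_{n\ge1}\lambda_n\gamma_ns^n\Big).
\]
If $\mu=\sum n_a[a]$ is finitely supported of total mass one, then
$t_\mu=\prod_a\big([a](t)/a\big)^{n_a}$. Let $I$ be the ideal of measures of
total mass zero, and write $\End$ for the space of \Eoo\ endomorphisms.

\begin{thm}[cf.\ \S\ref{sec:MU}]\label{thm:MU}
\textup{(i)} For every prime $p$, the monoid $\pi_0\End(MU^\wedge_p)$ is
isomorphic to $1+I$. The endomorphism attached to $\mu$ sends $t$ to $t_\mu$
and $\gamma_n$ to $\lambda_n\gamma_n$. On each component, $\pi_i\cong I$ for
all $i\ge1$.

\textup{(ii)} The monoid $\pi_0\End(MU)$ consists of the sequences of integers
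$(\lambda_n)_{n\ge1}$ which are, for every $p$, the moments of a measure of
total mass one on $\Z_p^\times$. Up to \Eoo\ homotopy, the only \Eoo\
automorphisms of $MU$ are the identity and complex conjugation.
\end{thm}

\begin{rmk}
In contrast, every homotopy ring map $MU\to MU$ refines to an $\mathrm E_2$
map \cite{CM}. The existence of the $p$-adic maps in Theorem \ref{thm:MU}
comes from the stable Adams conjecture \cite{Fr,BK}. Our contribution is that
there are no others, that their \Eoo\ refinements are unique up to homotopy,
and the calculation of the higher homotopy groups. The closest earlier result
known to us is a rigidity theorem of Carmeli and Luecke for automorphisms of
$MU$ as a cyclotomic base \cite{CL}. We do not decide whether every
$\mathrm H_\infty$ endomorphism of $MU$ is \Eoo.
\end{rmk}

\para{Topological motivations and statement of results}
An \Eoo\ map between bordism spectra is geometric if it is induced by an
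infinite loop map of classifying spaces that respects the spherical
fibrations. Theorem \ref{thm:MU} follows from the answers to two questions:
whether all \Eoo\ maps are geometric, and what the spectrum classifying stable
spherical fibrations is. Both answers are simplest after an unramified
extension.

Let $S$ be the $p$-complete sphere, $k=\overline\F_p$ and $W=W(k)$. Let $S_W$
be the spherical Witt vectors of $k$. A spectrum $x$ has \emph{finite height}
if $K(n)_*x=0$ for all large $n$. Examples are the covers of $ku$, $ko$ and
$tmf$.

\begin{thm}[cf.\ \S\ref{sec:rigid}]\label{thm:Thom}
Let $x$ be a connective spectrum of finite height. Let $y$ be a simply
connected $p$-complete spectrum of finite type such that $\Omega^\infty y$ has
torsion-free $p$-adic homology. For any $f\colon x\to\bgl S_W$ and
$g\colon y\to\bgl S_W$, passage to $p$-complete Thom spectra is an equivalence
\[
 \Map_{/\bgl S_W}(x,y)\xrightarrow{\ \sim\ }\Map_{\mathrm{CAlg}_{S_W}}(Mf,Mg).
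\]
\end{thm}

The target may be $MU$, $MSU$, $MU\langle6\rangle$ or $MSp$. The source may be
the Thom spectrum of any connected cover of $ku$ or $ko$.

Write $L=L_{K(1)}$. For a $p$-complete spectrum $T$, put
\[
 \tc(T)=\fib(T\to LT),\qquad c(T)=\tau_{\ge2}\,\tc(T).
\]
Then $c(S)$ and $c(\mathrm{sl}_1S)$ are the additive and the multiplicative
delooping of the space $\operatorname{coker}J$.

\begin{thm}[cf.\ \S\ref{sec:units}]\label{thm:units}
Let $p$ be any prime.

\textup{(i)} There is an equivalence of spectra
$\gl S_W\simeq Hk^\times\oplus S_W\oplus z$, where $Lz\simeq LS$ and the fiber
of $z\to Lz$ has no homotopy above degree $1$.

\textup{(ii)} There is a map of spectra $\gl S\to S$ which induces an
equivalence $c(\mathrm{sl}_1S)\simeq c(S)$.
\end{thm}

For odd $p$, Tornehave's splitting \cite[VIII.4]{May} and part (ii) together
identify the spectrum of units in additive terms:
\[
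 \mathrm{sl}_1S\simeq\tau_{\ge1}L_{K(1)}S\ \oplus\ c(S).
\]

\begin{rmk}
Carmeli, Nikolaus and Yuan proved rigidity for spherical group rings of
finitely generated abelian groups \cite{CNY}. Theorem \ref{thm:group} below is
a counterpart for connected spectra, and the idea of combining the chromatic
Fourier transform with chromatic convergence is taken from their work.
Resolving Eilenberg--Mac\,Lane spaces by Wilson spaces is an idea of Hopkins
and Ravenel \cite{HR}.

The $K(n)$-localizations of $\gl S$ and $S$ were known to agree, one height
$n\geq 1$ at a time, by the Bousfield--Kuhn functor. The polynomials $P_r$ of
\S\ref{sec:units} are those of Rezk's formula for the resulting logarithms
\cite{Rezk}. The exponential in \S\ref{sec:units} is Tornehave's, with a base
that is not fixed by Frobenius. Carmeli used the Segal conjecture to compute
the strict units of $S_W$ \cite{Car}.
\end{rmk}

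\para{Outline of the paper}
In \S\ref{sec:general} we fix notation and record two convergence results. In
\S\ref{sec:cross} we show that the units of a group ring, tested against a
spectrum of finite height, are additive in the group. In \S\ref{sec:rigid} we
deduce that such units are grouplike and prove Theorem \ref{thm:Thom}. In
\S\ref{sec:units}, which is independent of the previous two sections, we prove
Theorem \ref{thm:units} by computing norms in Burnside rings. The two theorems
are combined in \S\ref{sec:MU}.

\para{Conventions}
Except in the proof of Theorem \ref{thm:MU}(ii), we fix $p$. Smash products,
group rings, Thom spectra, $KU$, $bu=\tau_{\ge2}KU$ and integral homology are
$p$-completed. \emph{Finite type} means that each homotopy group is finitely
generated over $\Z_p$. We write $\Map$ for mapping spaces and $\map$ for
mapping spectra. A spectrum is \emph{$n$-truncated} if it has no homotopy above
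degree $n$. We write $Y=\Omega^\infty y$, $Y'=\Omega^\infty y'$, and so on.

\section{General notions}\label{sec:general}

\para{Units and Thom spectra}\label{p:units}
For connective $x$, the functor $A\mapsto\Map(x,\gl A)$ on \Eoo\ rings
preserves limits. For connective $A$ and connected $y$, put
\[
 U_A(y)=\fib\big(\gl A[Y]\to\gl A\big).
\]
Its underlying space is $\Omega^\infty(A\otimes\Sigma^\infty Y)$, and there is
a natural map $y\to U_A(y)$.

Given $f\colon x\to\bgl S_W$ and a $p$-complete \Eoo\ $S_W$-algebra $A$, the
space of algebra maps $Mf\to A$ is the space of lifts of $f$ to
$\fib(\bgl S_W\to\bgl A)$ \cite{ABGHR}.

We use the following theorem of Ando, Hopkins and Rezk
\cite[Theorem 4.11]{AHR}: if $A$ is an $L_n$-local \Eoo\ ring, the fiber of
$\gl A\to L_n\gl A$ is torsion and $n$-truncated.

\para{Spherical Witt vectors}\label{p:witt}
Call a spectrum \emph{free} if it is the $p$-completion of a sum of copies of
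$S$. The spectrum $S_W$ is free with $\pi_0=W$. It has a Frobenius automorphism
$\sigma$, and $S_W^{h\Z}=S$. Since $S$ has finite type, any product of copies
of $S$ is free. Hence $S_W$ is a retract of such a product.

\para{Chromatic convergence}
Call a connective $p$-complete $S_W$-module \emph{admissible} if each of its
homology groups is finite free over $W$. For $N\ge1$ put
\[
 T^{(N)}=\lim_n L_{K(N)\vee\dots\vee K(n)}T.
\]

\begin{lem}\label{lem:conv}
If $T$ is admissible, then $T\to T^{(N)}$ is an equivalence for every $N\ge1$.
In particular $\map(x,T)=0$ for every $x$ of finite height.
\end{lem}
\begin{proof}
Let $V$ be a generalized Moore spectrum of type $N$. The spectrum
$BP\otimes T$ is the completion of a free $BP$-module, so $BP_*(T\otimes V)$
has finite projective dimension. Bounded below spectra with this property are
the limits of their chromatic towers \cite{Bar}. Thus
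\[
 T\otimes V\simeq\lim_nL_n(T\otimes V)\simeq T^{(N)}\otimes V.
\]
The spectrum $T$ is $H\F_p$-local, hence $V$-local. The spectrum $T^{(N)}$ is
$V$-local because $K(n)_*V\neq0$ for $n\ge N$. A $V$-equivalence between
$V$-local spectra is an equivalence.
\end{proof}

\para{Eilenberg--Moore resolutions}\label{p:EM}
Let $y\to a\to b$ be a fiber sequence of connected spectra with $b$ simply
connected. Then $y=\Tot y^\bullet$, where $y^s=a\oplus b^{\oplus s}$ is the
cobar construction. By strong convergence of the Eilenberg--Moore spectral
sequence \cite{Bou}, we have $A[Y]\simeq\Tot A[Y^\bullet]$ for every connective
$A$. The conormalization of $\pi_tU_A(y^\bullet)$ vanishes in cosimplicial
degree $s$ when $t<2s$. So $\Tot U_A(y^\bullet)$ is connective, and
\begin{equation}\label{eq:EM}
 U_A(y)\simeq\Tot U_A(y^\bullet)
\end{equation}
as spectra.

\section{Cross effects of units}\label{sec:cross}

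\para{Set-up}\label{p:setup}
Let $R$ be an admissible \Eoo\ $S_W$-algebra with $\pi_0R=W$. Let $x$ be a
connective spectrum with $K(n)_*x=0$ for $n>h\geq0$. Call a spectrum
\emph{elementary} if it is a finite sum of spectra $\Sigma^jH\F_p$ with
$j\ge1$.

In this section $y$ and $y'$ are elementary and $m$-truncated. Projections make
$y\oplus y'$, $y$, $y'$, $0$ into a square. For a functor $A$ from connected
spectra to \Eoo\ rings, let $\cre(A)$ be the total fiber of the square of
spaces obtained by applying $\Map(x,\gl A(-))$. It takes limits of functors to
limits of spaces.

\para{Fourier transforms and characters}
Let $E$ be a Morava E-theory of height $j\ge m$ with residue field $k$. We need
three known facts.
\begin{itemize}
\item[(a)] The map $L_{K(j)}S\to E$ is descendable among $K(j)$-local spectra
\cite[\S10]{Mat}. So each $K(j)$-local $T$ is the totalization of
$L_{K(j)}(E^{\otimes\bullet+1}\otimes T)$, and every exact functor preserves
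this totalization.
\item[(b)] Let $Z=\Omega^\infty\Sigma^jy^\vee$, where $y^\vee$ is the
$\F_p$-linear dual. There is an equivalence of \Eoo\ $E$-algebras
$L_{K(j)}E[Y]\simeq E^Z$, natural for $\F_p$-linear maps of $y$. Both sides are
finite free $E$-modules \cite[\S\S3.4, 5.3]{HLur}, \cite{BCSY}.
\item[(c)] Let $1\le i\le j$. Each $K(i)$-local \Eoo\ $E$-algebra $B$ has a
faithfully flat extension $B'$ with the following property. For each
$K(i)$-local $B'$-algebra $B''$ there is an equivalence of \Eoo\ rings
\[
 B''\otimes_EE^Z\simeq (B'')^{\mathcal L^{j-i}Z},
\]
natural in the $p$-finite space $Z$. Here $\mathcal L$ is the free loop space.
This is transchromatic character theory \cite{Sta}, in the form of
\cite[\S\S2.7, 4.2, 4.3, 4.7]{Ell3}.
\end{itemize}

\begin{lem}\label{lem:local}
If $N>\max(2m,m+h)$, then $\cre\big(R[\Omega^\infty-]^{(N)}\big)$ is
contractible.
\end{lem}
\begin{proof}
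By chromatic fracture it suffices to treat the functors
\[
 A(y)=L_{K(i_1)}\cdots L_{K(i_r)}R[Y],\qquad N\le i=i_1<\dots<i_r=j.
\]
By (a) we may replace $R$ by an $E$-algebra. By (b), the square in question is
then obtained from $A(y)=B\otimes_EE^Z$, where $B=A(0)$ is a $K(i)$-local
$E$-algebra.

On $B$-modules, $K(i)$-localization is a completion and preserves limits. By
flat descent along $B\to B'$ and (c), we may therefore assume that
$A(y)=B^{Z_1}$ with $Z_1=\mathcal L^{j-i}Z$. The projections of $y\oplus y'$
correspond to the inclusions of the factors of $Z_1\times Z_1'$. Hence
\[
 \cre(A)=\Map(v,\gl B),\qquad v=x\otimes\Sigma^\infty(Z_1\wedge Z_1').
\]

The spaces $Z_1$ and $Z_1'$ are finite products of spaces $K(\F_p,q)$ with
$q\ge i-m>h$. They are $K(n)$-acyclic for $0\le n\le h$ by \cite{RW}, while $x$
is $K(n)$-acyclic for $n>h$. So $L_iv=0$, and $\Map(v,\gl B)=\Map(v,d)$ with
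$d=\fib(\gl B\to L_i\gl B)$. By (\ref{p:units}), $d$ is $i$-truncated. But $v$
is $2(i-m)$-connective and $2(i-m)>i$.
\end{proof}

The ring $R[Y]$ is in general not admissible, so Lemma \ref{lem:conv} does not
apply to it. It is enough to show that it is a retract of $R[Y]^{(N)}$.

\begin{prop}\label{prop:add}
The projections induce an equivalence
\[
 \Map(x,U_R(y\oplus y'))\simeq\Map(x,U_R(y))\times\Map(x,U_R(y')).
\]
\end{prop}
\begin{proof}
The map of spectra $U_R(y\oplus y')\to U_R(y)\oplus U_R(y')$ has a section. So
we must show that $\cre(R[\Omega^\infty-])$ is contractible.

Since $H\F_p=BP\langle m\rangle/(p,v_1,\dots,v_m)$, the spectrum
$\Sigma^jH\F_p$ is the total fiber of an $(m+1)$-cube. Its vertices are spectra
$\Sigma^qBP\langle m\rangle^\wedge_p$ with
\[
 j+m+1\le q\le j+m+1+\sum_{n=0}^m(2p^n-2).
\]
For $j\le m$, the upper bound is less than $2(1+p+\dots+p^m)$. In this range
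$\Omega^\infty\Sigma^qBP\langle m\rangle$ is a factor of
$\Omega^\infty\Sigma^qBP$ and has torsion-free homology \cite{Wil}. Taking sums
of such cubes, we present the whole square $y\oplus y'$, $y$, $y'$, $0$ by total
fibers.

Apply the cobar construction in each of the $m+1$ directions. This writes $y$ as
the limit of a multicosimplicial spectrum $y^\alpha$ whose terms are finite sums
of vertices. Each $R[Y^\alpha]$ is admissible. The total fiber of a proper face
of the cube is simply connected, so (\ref{p:EM}) applies in each direction in
turn and gives $R[Y]\simeq\lim R[Y^\alpha]$. By Lemma \ref{lem:conv} we obtain
\Eoo\ maps
\[
 R[Y]\longrightarrow R[Y]^{(N)}\longrightarrow
 \lim_\alpha R[Y^\alpha]^{(N)}\simeq\lim_\alpha R[Y^\alpha]\simeq R[Y]
\]
whose composite is the identity. They are natural on the square. Thus
$\cre(R[\Omega^\infty-])$ is a retract of the contractible space in Lemma
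\ref{lem:local}.
\end{proof}

\section{Rigidity of group rings and Thom spectra}\label{sec:rigid}

\begin{thm}\label{thm:group}
Let $R$ and $x$ be as in \textup{(\ref{p:setup})}. For every connected
$p$-complete spectrum $y$ of finite type, the map
$\map(x,y)\to\map(x,U_R(y))$ is an equivalence of spectra.
\end{thm}

In particular, the space of augmented \Eoo\ $R$-algebra maps
$R[\Omega^\infty x]\to R[Y]$ is $\Map(x,y)$.

\para{Grouplike units}
For a finite pointed set $P$, write $y^P$ for the spectrum of pointed maps from
$P$ to $y$. Define the spectrum of natural transformations
\[
 G_A(y)=\int_P\map\big(S^P,U_A(y^P)\big).
\]
The map $y\to U_A(y)$ factors as $y\to G_A(y)\to U_A(y)$, where the second map
is evaluation at $P=S^0$.

\begin{lem}\label{lem:grouplike}
If $y$ is elementary, then $y\to\tau_{\ge0}G_R(y)$ is an equivalence.
\end{lem}
\begin{proof}
First take coefficients in $k$. A point of $\Omega^\infty G_k(y)$ is a natural
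transformation $k[\Omega^\infty S^P]\to k[Y^P]$ of augmented \Eoo\ algebras.
These functors of $P$ encode cocommutative coalgebras in \Eoo\ algebras. So
$\Omega^\infty G_k(y)$ is the space of maps of bicommutative bialgebras
$k[\Omega^\infty S]\to k[Y]$.

Bialgebras are also commutative monoids in cocommutative coalgebras
\cite[\S3.3]{Ell1}. By adjunction, we get the space of \Eoo\ monoid maps from
$\Omega^\infty S$ to the space of coalgebra maps $k\to k[Y]$. By finite type
duality the latter is the space of \Eoo\ $k$-algebra maps $k^Y\to k$. This is
$Y$ by Mandell's theorem \cite{Man}, as $k=\overline\F_p$. The lemma for $k$
follows.

It remains to show that $G_R(y)\simeq G_k(y)$. The ring $R$ is obtained from
$k$ by limits of towers of square-zero extensions, first through the $W/p^n$ and
then through the $\tau_{\le n}R$. Each extension is by a shift $M$ of a finitely
generated $W$-module. It changes $U(y^P)$ by the fiber
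$M\otimes\Sigma^\infty Y^P$, naturally in $P$. Reducing modulo $p$, we need only
show that
\[
 \int_P\map\big(S^P,k\otimes\Sigma^\infty Y^P\big)=0.
\]

This spectrum is the $k$-linear dual of the coend $\int^PS^P\otimes\Phi(P)$,
where $\Phi(P)$ is the reduced $k$-cochain complex of $Y^P$. For any reduced
functor $\Phi$, extended to simplicial sets by realization, this coend is
$\operatorname{colim}_n\Sigma^{-n}\Phi(S^n)$. Indeed, both constructions
preserve colimits and they agree on corepresentable functors. Our $\Phi(P)$ is
the augmentation ideal of a tensor power of $k^Y$. So the colimit is the fiber
of the \Eoo\ cotangent complex $L_{k^Y/k}$ at the augmentation \cite{BM}. This
cotangent complex vanishes for $p$-finite $Y$ \cite[\S2.4]{DAG13}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Put $D(y)=\map(x,U_R(y)/y)$. We must show that $D(y)=0$.

Suppose first that $y$ is elementary. By Yoneda's lemma,
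$\int_P\map(S^P,U_R(y)^P)=U_R(y)$. Under this identification
$G_R(y)\to U_R(y)$ is induced by the maps $U_R(y^P)\to U_R(y)^P$. These become
equivalences on applying $\Map(x,-)$, by Proposition \ref{prop:add}. With Lemma
\ref{lem:grouplike} we get
\[
 \Map(x,y)\simeq\Map(x,G_R(y))\simeq\Map(x,U_R(y)).
\]
Thus $D(y)$ is $0$-truncated for all elementary $y$.

Apply \eqref{eq:EM} to $y\to0\to\Sigma y$. This gives
$D(y)=\Tot D((\Sigma y)^{\oplus\bullet})$, and the term of cosimplicial degree
zero vanishes. So if $D$ is $n$-truncated on all elementary spectra, it is
$(n-1)$-truncated on them. Hence it vanishes on them.

Now consider the class of $y$ such that $D(y\oplus v)=0$ for all elementary $v$.
It contains $0$. By \eqref{eq:EM} it is closed under taking the fiber of a map
to $\Sigma^jH\F_p$ with $j\ge2$. By Postnikov induction it contains every
connected spectrum whose total homotopy is a finite $p$-group.

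For general $y$, put $y_n=\tau_{\le n}(y/p^n)$. Then $y=\lim y_n$, and
$Y\to\{Y_n\}$ is a pro-isomorphism on each mod $p$ homology group. So
$U_R(y)=\lim U_R(y_n)$ and $D(y)=\lim D(y_n)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Thom}]
Put $R=Mg$. It is admissible with $\pi_0R=W$, by the Thom isomorphism. Its
tautological orientation is a map $y\to\fib(\bgl S_W\to\bgl R)$. By
(\ref{p:units}), it suffices to show that $\map(x,-)$ kills the cofiber of this
map. That cofiber is also the cofiber of the induced map $\fib(g)\to\gl R$.

The coproducts $y^{\oplus(n+1)}$ form a cosimplicial spectrum over $\bgl S_W$
with totalization zero. Their Thom spectra form the Amitsur complex
$R^{\otimes(n+1)}$ of $S_W\to R$. Put
\[
 w^n=\fib\big(y^{\oplus(n+1)}\to\bgl S_W\big),\qquad
 d^n=\operatorname{cofib}\big(w^n\to\gl R^{\otimes(n+1)}\big).
\]
Then $\Tot w^\bullet=\gl S_W$. Since $R/S_W$ is $2$-connective, the Amitsur
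complex converges, and the connectivity argument of (\ref{p:EM}) gives
$\Tot\gl R^{\otimes(\bullet+1)}=\gl S_W$. Hence $\Tot d^\bullet=0$.

Choose any one summand of $y^{\oplus(n+1)}$. Shearing identifies this spectrum
over $\bgl S_W$ with $(y,g)\oplus(y^{\oplus n},0)$. It therefore identifies
$R^{\otimes(n+1)}$ with $R[Y^n]$, and gives
\[
 d^n\simeq d^0\oplus U_R(y^{\oplus n})/y^{\oplus n}.
\]
By Theorem \ref{thm:group}, every structure map of $\map(x,d^\bullet)$ is an
equivalence. So $\map(x,d^0)=\Tot\map(x,d^\bullet)=0$.
\end{proof}

\begin{rmk}
The extension to $S_W$ is necessary. Taking homotopy fixed points of $\sigma$ in
Theorem \ref{thm:group} shows that $\Map(x,U_S(y))$ is the free loop space of
$\Map(x,y)$.
\end{rmk}

\section{Norms and the units of the sphere}\label{sec:units}

\para{Set-up}
Write $\gl S_W=Hk^\times\oplus\g$, where $\g$ is $p$-complete with
$\pi_0\g=1+pW$. Put $c=c(S)$. We use these classical facts about the image of
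$J$. The group $\pi_0\tc(S)$ is finite, $\pi_1\tc(S)=0$, and $c$ has finite
homotopy groups. By Sullivan's splitting, the map of spaces
$\Omega^\infty c\to\Omega^\infty S$ has a retraction \cite[V.4]{May}. For a free
spectrum $T$ we have $c(T)=T\otimes c$ and $\pi_1\tc(T)=0$.

\begin{lem}\label{lem:translate}
Translation by $1$ on $\Omega^\infty S_W$ lifts to an equivalence of spaces
$\Omega^\infty c(S_W)\simeq\Omega^\infty c(\g)$.
\end{lem}
\begin{proof}
By the Bousfield--Kuhn functor, $\g\to\gl LS_W$ is a $K(1)$-equivalence and
$L\g\simeq LS_W$ \cite{Rezk}. Translation identifies the underlying spaces of
$c(S_W)$ and $\tau_{\ge2}\fib(\g\to\gl LS_W)$. So it suffices to show that
$\delta=\fib(\gl LS_W\to L\g)$ is $1$-truncated.

In positive degrees $\delta$ agrees with the $p$-completion of a $1$-truncated
spectrum, by (\ref{p:units}). So it is $2$-truncated and $\pi_2\delta$ is
torsion-free. But $\pi_2\delta$ lies in an exact sequence between the torsion
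groups $\pi_3LS_W$ and $\pi_2LS_W$.
\end{proof}

\para{Marks of norms}
Let $V$ be an elementary abelian $p$-group and $A(V)$ its Burnside ring tensored
with $\Z_p$. The Segal conjecture \cite{AGM} and (\ref{p:witt}) give
$S_W^0(BV)=A(V)\otimes W$. An element $\xi$ of this ring is determined by its
\emph{marks} $\xi_H\in W$ for $H\le V$, which extend the fixed point counts
linearly. The marks of an element are all congruent modulo $p$.

A unit $u\in1+pW$ is a map $S\to\g$. Write $X\mapsto u^X$ for the induced map
$A(V)\to\g^0(BV)\subset(A(V)\otimes W)^\times$. For a $V$-set $X$, define
\[
 O_H(X;T)=\sum_{O\in X/H}T^{\log_p|O|},
\]
and extend linearly in $X$. Put $P_r(T)=\prod_{i=0}^{r-1}(1-p^{i-1}T)$.

\begin{lem}\label{lem:marks}
We have $\log\,(u^X)_H=O_H(X;\sigma)\log u$, and
\[
 O_H(X;T)=\sum_{K\le H}X_K\,(T/p)^{\rk H/K}P_{\rk K}(T).
\]
\end{lem}
\begin{proof}
For the first formula, restrict to $H$ and take $X$ to be one orbit. By
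inflation we may assume that it is the free orbit. Transfers in $\g$ are
multiplicative norms, so $u^X$ is the norm of $u$ from the trivial group to $H$.
Norms are additive modulo transfers from proper subgroups. So the mark at $H$ of
the norm defines a ring endomorphism of $W$. It is congruent modulo $p$ to the
mark $u^{|H|}$ at the trivial subgroup. It is therefore $\sigma^{\rk H}$.

For the second formula, let $\mu$ be the M\"obius function of the subgroup
lattice. The number of points with stabilizer $D$ is
$\sum_{K\ge D}\mu(D,K)X_K$, and each contributes $(T/p)^{\rk H/D}$. If $K/D$ has
rank $j$, then $\mu(D,K)=(-1)^jp^{j(j-1)/2}$. The $q$-binomial theorem now gives
$\sum_{D\le K}\mu(D,K)(T/p)^{\rk K/D}=P_{\rk K}(T)$.
\end{proof}

\para{The exponential}
For $r\ge2$, write $P_r=P_2Q_r$ with $Q_r(T)=\prod_{i=1}^{r-2}(1-p^iT)$. Define
\[
 \omega\colon1+pW\to W,\qquad
 \omega(u)=P_2(\sigma)\log u=(1-\sigma)(1-\sigma/p)\log u.
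\]
This map is onto. Indeed, $\log\colon1+pW\to pW$ is onto; for $p=2$ use
$\log(1+2a)\equiv2(a-a^2)\bmod4$. The map $1-\sigma/p\colon pW\to W$ is
bijective, and $1-\sigma\colon W\to W$ is onto with kernel $\Z_p$. Since $S_W$
is free, we can choose a map of spectra
\[
 e\colon S_W\longrightarrow\g\qquad\text{with}\qquad
 \omega\circ\pi_0e=\mathrm{id}_W.
\]

Put $\Lambda(V)=c^0(BV)$. By Sullivan's retraction it is a submodule of $A(V)$.
By (\ref{p:witt}) and Lemma \ref{lem:translate},
\[
 c(S_W)^0(BV)=\Lambda(V)\otimes W,\qquad c(\g)^0(BV)=1+\Lambda(V)\otimes W.
\]
Let $\mathcal N$ be the set of noncyclic subgroups of $V$.

\begin{lem}\label{lem:lattice}
Elements of $\Lambda(V)$ have zero marks at cyclic subgroups, and the other
marks make $\Lambda(V)$ a lattice of full rank in $\Z_p^{\mathcal N}$. The
logarithm, taken mark by mark, is injective on $1+\Lambda(V)\otimes W$.
\end{lem}
\begin{proof}
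The kernel of $A(V)\to KU^0(BV)$ consists of the elements with zero marks at
cyclic subgroups, and it contains $\Lambda(V)$. The index is finite, because
$\pi_0\tc(S)$ and the kernel of $(LS)^0(BV)\to KU^0(BV)$ are finite. This proves
the first statement. The second is clear for odd $p$.

Let $p=2$, and suppose that $1+X\ne1$ has zero logarithm. Its marks are $\pm1$.
It is therefore fixed by $\sigma$, and $X\in\Lambda(V)$. Choose $H$ minimal with
$X_H=-2$, and let $r\ge2$ be its rank. By Lemma \ref{lem:marks}, the polynomial
$O(T)=O_H(X;T)$ equals $-2P_r(T)$. So $O(1)=0$, and $O'(1)=Q_r(1)$ is odd.

Integration $(LS)^0(BH)\to\pi_0LS=\Z_2[\epsilon]/(2\epsilon,\epsilon^2)$ sends
the orbit $H/K$ to the $K(1)$-local cardinality $|BK|=|BC_2|^{\rk K}$. Carmeli
and Yuan showed that $|BC_2|=1+\epsilon$ \cite{CY}. So the restriction of $X$ to
$H$ is sent to
\[
 (1+r\epsilon)O(1)+\epsilon\,O'(1)=\epsilon\ne0.
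\]
This is impossible, since $X$ maps to zero in $(LS)^0(BV)$.
\end{proof}

\begin{prop}\label{prop:cokJ}
The map $c(e)\colon c(S_W)\to c(\g)$ is an equivalence.
\end{prop}
\begin{proof}
Let $\xi\in\Lambda(V)\otimes W$. By Lemmas \ref{lem:marks} and
\ref{lem:lattice} and the choice of $e$,
\begin{equation}\label{eq:triangular}
 \log e(\xi)_H=\sum_{K\le H,\ K\in\mathcal N}
 (\sigma/p)^{\rk H/K}\,Q_{\rk K}(\sigma)\,\xi_K .
\end{equation}
Let $\kappa\subset k$ be a finite field and put
$\Lambda_\kappa=\Lambda(V)\otimes W(\kappa)$. The operator in
\eqref{eq:triangular} commutes with $\sigma$, and the logarithm is injective. So
$e$ maps $\Lambda_\kappa$ into $1+\Lambda_\kappa$.

We compare volumes in $W(\kappa)[1/p]^{\mathcal N}$. The operator in
\eqref{eq:triangular} is triangular, and its diagonal entries $Q_r(\sigma)$ are
automorphisms of $W(\kappa)$. So $\log e(\Lambda_\kappa)$ has the same volume as
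$\Lambda_\kappa$. The logarithm has unit Jacobian and is injective on
$1+\Lambda_\kappa$, so $\log(1+\Lambda_\kappa)$ has this volume too. Nested
compact open subgroups of equal volume coincide. Hence
\begin{equation}\label{eq:onto}
 e(\Lambda_\kappa)=1+\Lambda_\kappa .
\end{equation}

By Lemma \ref{lem:translate}, $e$ gives a self-map $\phi$ of the space
$C=\Omega^\infty c(S_W)$. It acts on $[BV,C]$ by $\xi\mapsto e(\xi)-1$. The
space $C$ is the filtered colimit of its retracts
$C_\kappa=\Omega^\infty c(S_{W(\kappa)})$, and $[BV,C_\kappa]=\Lambda_\kappa$.

The mod $p$ homology of a symmetric group is spanned by classes from elementary
abelian subgroups \cite[\S3]{Qui}. By the Barratt--Priddy--Quillen theorem, that
of $\Omega^\infty_0S$ is spanned by the images of maps from the spaces $BV$. The
same holds for $C_\kappa$, which is a retract of a finite power of
$\Omega^\infty_0S$. So \eqref{eq:onto} implies
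\[
 H_*(C_\kappa;\F_p)\subset\phi_*H_*(C_\kappa;\F_p)
 \qquad\text{inside }H_*(C;\F_p).
\]
The left side is finite-dimensional in each degree. Thus $\phi_*$ maps it
isomorphically onto itself. Taking the union over $\kappa$, we see that $\phi$
is a mod $p$ homology equivalence. Since $C$ is simply connected with
$p$-primary torsion homotopy groups, $\phi$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}]
(i) Let $z$ be the cofiber of $e$. Proposition \ref{prop:cokJ} and
$\pi_1\tc(S_W)=0$ show that $\tc(z)$ is $1$-truncated. Hence $K(n)_*z=0$ for
$n\ge2$. By Lemma \ref{lem:conv} we have $\map(z,S_W)=0$, so
$\g\simeq S_W\oplus z$.

To identify $Lz$, we use Rezk's formula \cite[Theorem 1.9]{Rezk} for the
$K(1)$-local ring $KU\otimes S_W$. It says that
\[
 \g\to L\g\simeq LS_W\to KU\otimes S_W
\]
is $(1-\sigma/p)\log$ on $\pi_0$. So on completed $K$-homology,
$Le\colon LS_W\to LS_W$ is a section of $1-\sigma\colon W\to W$. The image of
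this section is complementary to $\Z_p$. Thus $Le$ and the unit give an
equivalence $LS_W\oplus LS\to LS_W$, and $Lz\simeq LS$.

(ii) Regard $z$ as a summand of $\g$. Since $\map(z,\g/z)=0$, the automorphism
$\sigma$ acts on the cofiber sequence $z\to\g\to\g/z$.

We claim that $\pi_0z=\ker\omega$. The spectrum $c$ is $K(1)$-acyclic and
$2$-connective, so every map $c\to z$ is null. Hence $u^X=1$ for $u\in\pi_0z$
and $X\in\Lambda(V)$. Take $V$ of rank two and $X\ne0$. Lemma \ref{lem:marks}
gives $X_V\,\omega(u)=0$, so $\pi_0z\subset\ker\omega$. Both groups are
complementary to the image of $\pi_0e$, so they are equal.

Thus $\g/z$ is free, and $\omega$ identifies its $\pi_0$ with $W$ compatibly
with $\sigma$. It follows that $(\g/z)^{h\Z}\simeq S$. Also $\g^{h\Z}$ is the
$p$-completion of $\gl S$. We obtain a fiber sequence
\[
 z^{h\Z}\longrightarrow(\gl S)^\wedge_p\longrightarrow S.
\]
The functor $\tc$ is exact, so $\tc(z^{h\Z})$ is $1$-truncated. Therefore the
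second map is an equivalence on $c(-)$.
\end{proof}

\section{\Eoo\ endomorphisms of complex cobordism}\label{sec:MU}

\para{Set-up}
Let $J\colon bu\to\bgl S\to\bgl S_W$ be the complex $J$-homomorphism. Its Thom
spectrum is $MU_W=MU\otimes S_W$. We recall three facts.

First, $\pi_*\map(KU,KU)=KU_*[[\Z_p^\times]]$, with $[a]$ acting as the Adams
operation $\psi^a$. Since $KU/bu$ is $0$-truncated, $\pi_i\map(bu,bu)$ agrees
with this for $i\ge0$. Second, taking homotopy fixed points of $\Z_p^\times$ in
the target gives $\map(KU,\Sigma LS)\simeq KU$. Third, the stable Adams
conjecture \cite{Fr,BK} says that $J\psi^q\simeq J$ for primes $q\ne p$. The
ideal $I$ is generated by finitely many such elements $\psi^q-1$. So
\begin{equation}\label{eq:adams}
 J\circ\mu\simeq\varepsilon(\mu)J,
\end{equation}
where $\varepsilon(\mu)\in\Z_p$ is the total mass of $\mu$.

\begin{proof}[Proof of Theorem \ref{thm:MU}]
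(i) Let $\mathcal E$ be the space of \Eoo\ $S_W$-algebra endomorphisms of
$MU_W$. By Theorem \ref{thm:Thom}, it is the fiber over $J$ of
\[
 J_*\colon\Map(bu,bu)\longrightarrow\Map(bu,\bgl S_W).
\]
By Theorem \ref{thm:units}(i) and Lemma \ref{lem:conv}, the target is
$\Map(bu,\Sigma z)$. The spectrum $\map(bu,\Sigma\tc(z))$ is $0$-truncated. So
\[
 \pi_i\map(bu,\Sigma z)\longrightarrow\pi_i\map(KU,\Sigma LS)\cong\pi_iKU
\]
is bijective for $i\ge2$ and injective for $i=1$.

The image of $J$ in $\pi_0KU=\Z_p$ is a unit. Indeed, the image of $J$ on
homotopy groups contains $\alpha_1$ if $p$ is odd and $\nu$ if $p=2$. These
classes are not divisible by $p$, and they lie in degrees where $z$ and $Lz$
agree. By \eqref{eq:adams} and Bott periodicity, $J_*$ is thus identified on
each positive even homotopy group with
$\varepsilon\colon\Z_p[[\Z_p^\times]]\to\Z_p$. Moreover $J\circ\mu\simeq J$ if
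and only if $\varepsilon(\mu)=1$. We conclude that
\[
 \pi_0\mathcal E=1+I,\qquad \pi_{2i-1}\mathcal E=0,\qquad
 \pi_{2i}\mathcal E\cong I\qquad(i\ge1),
\]
and that all of these inject into $\pi_*\Map(bu,bu)$.

The map $\mathcal E\to\Map(bu,bu)$ is $\sigma$-invariant. So $\sigma$ fixes each
component of $\mathcal E$ and acts trivially on its homotopy groups. Since
$MU^\wedge_p=MU_W^{h\Z}$, we have $\End(MU^\wedge_p)=\mathcal E^{h\Z}$. The
components of $\mathcal E$ are simply connected. Hence $\mathcal E^{h\Z}$ has
$\pi_0=1+I$, and $\pi_i\cong I$ for each $i\ge1$. Composition corresponds to
multiplication of measures, by functoriality of Thom spectra.

Under the Thom isomorphism, the endomorphism attached to $\mu$ acts on ordinary
cohomology as $\mu$ acts on that of $BU$. It thus multiplies $\mathrm{ch}_n$ by
$\lambda_n$. Rationally, the tautological Thom class is
$\exp(\sum n!\,\gamma_n\mathrm{ch}_n)$ times the ordinary one. So the
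endomorphism sends $\gamma_n$ to $\lambda_n\gamma_n$ and $t$ to $t_\mu$.

(ii) Apply $\Map_{\mathrm{CAlg}}(MU,-)$ to the arithmetic square of $MU$. The
\Eoo\ $\Q$-algebra $MU_\Q$ is free on the $\gamma_n$. So if $A$ is rational with
even homotopy, the components of $\Map_{\mathrm{CAlg}}(MU,A)$ are simply
connected and are indexed by the images of the $\gamma_n$. Hence $\pi_0\End(MU)$
is the fiber product of the sets of components. By (i), it is the set of
rational sequences $(\lambda_n)$ which are the moments of an element of $1+I$ at
every prime. Such a sequence is integral, and it determines the measures.

For an automorphism, each $\lambda_n$ is $\pm1$. Since $a^2\equiv1\bmod8$ on
$\Z_2^\times$, we have $\lambda_{n+2}\equiv\lambda_n\bmod8$ for $n\ge0$, where
$\lambda_0=1$. So $\lambda_n=\lambda_1^n$. The two possibilities are the
identity and complex conjugation.
\end{proof}

\begin{thebibliography}{ABGHR}\small\setlength{\itemsep}{0pt}
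\bibitem[AGM]{AGM} J.~F. Adams, J.~H. Gunawardena, H. Miller, The Segal
conjecture for elementary abelian $p$-groups, Topology 24 (1985).
\bibitem[An]{Ando} M. Ando, Isogenies of formal group laws and power operations
in the cohomology theories $E_n$, Duke Math. J. 79 (1995).
\bibitem[ABGHR]{ABGHR} M. Ando, A. Blumberg, D. Gepner, M. Hopkins, C. Rezk,
Units of ring spectra, orientations, and Thom spectra via rigid infinite loop
space theory, J. Topol. 7 (2014).
\bibitem[AHR]{AHR} M. Ando, M. Hopkins, C. Rezk, Multiplicative orientations of
$KO$-theory and of the spectrum of topological modular forms, preprint, 2010.
\bibitem[AHS]{AHS} M. Ando, M. Hopkins, N. Strickland, The sigma orientation is
an $H_\infty$ map, Amer. J. Math. 126 (2004).
\bibitem[Bal]{Bal} W. Balderrama, Algebraic theories of power operations,
arXiv:2108.06802.
\bibitem[Bar]{Bar} T. Barthel, Chromatic completion, Proc. Amer. Math. Soc. 144
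(2016).
\bibitem[BCSY]{BCSY} T. Barthel, S. Carmeli, T. Schlank, L. Yanovski, The
chromatic Fourier transform, Forum Math. Pi 12 (2024).
\bibitem[BM]{BM} M. Basterra, M. Mandell, Homology and cohomology of $E_\infty$
ring spectra, Math. Z. 249 (2005).
\bibitem[BK]{BK} P. Bhattacharya, N. Kitchloo, The stable Adams conjecture and
higher associative structures on Moore spectra, Ann. of Math. 195 (2022).
\bibitem[Bo]{Bou} A.~K. Bousfield, On the homology spectral sequence of a
cosimplicial space, Amer. J. Math. 109 (1987).
\bibitem[BSY]{BSY} R. Burklund, T. Schlank, A. Yuan, The chromatic
Nullstellensatz, arXiv:2207.09929.
\bibitem[Ca]{Car} S. Carmeli, On the strict Picard spectrum of commutative ring
spectra, Compos. Math. 159 (2023).
\bibitem[CL]{CL} S. Carmeli, K. Luecke, Tate-valued characteristic classes II:
applications, arXiv:2510.01488.
\bibitem[CNY]{CNY} S. Carmeli, T. Nikolaus, A. Yuan, Maps between spherical
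group rings, preprint, 2024.
\bibitem[CY]{CY} S. Carmeli, A. Yuan, Higher semiadditive Grothendieck--Witt
theory, Comm. Amer. Math. Soc. 3 (2023).
\bibitem[CM]{CM} S. Chadwick, M. Mandell, $E_n$ genera, Geom. Topol. 19 (2015).
\bibitem[Fr]{Fr} E. Friedlander, The infinite loop Adams conjecture via
classification theorems for $\mathcal F$-spaces, Math. Proc. Cambridge Philos.
Soc. 87 (1980).
\bibitem[HLa]{HLaw} M. Hopkins, T. Lawson, Strictly commutative complex
orientation theory, arXiv:1603.00047.
\bibitem[HLu]{HLur} M. Hopkins, J. Lurie, Ambidexterity in $K(n)$-local stable
homotopy theory, preprint, 2013.
\bibitem[HR]{HR} M. Hopkins, D. Ravenel, Suspension spectra are harmonic, Bol.
Soc. Mat. Mexicana 37 (1992).
\bibitem[Lu1]{DAG13} J. Lurie, Derived algebraic geometry XIII: rational and
$p$-adic homotopy theory, preprint.
\bibitem[Lu2]{Ell1} J. Lurie, Elliptic cohomology I: spectral abelian varieties,
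preprint.
\bibitem[Lu3]{Ell3} J. Lurie, Elliptic cohomology III: tempered cohomology,
preprint.
\bibitem[Man]{Man} M. Mandell, $E_\infty$ algebras and $p$-adic homotopy theory,
Topology 40 (2001).
\bibitem[Mat]{Mat} A. Mathew, The Galois group of a stable homotopy theory, Adv.
Math. 291 (2016).
\bibitem[May]{May} J.~P. May, with F. Quinn, N. Ray and J. Tornehave,
\emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in
Math. 577, 1977.
\bibitem[Qu]{Qui} D. Quillen, The Adams conjecture, Topology 10 (1971).
\bibitem[RW]{RW} D. Ravenel, W.~S. Wilson, The Morava $K$-theories of
Eilenberg--MacLane spaces and the Conner--Floyd conjecture, Amer. J. Math. 102
(1980).
\bibitem[Re]{Rezk} C. Rezk, The units of a ring spectrum and a logarithmic
cohomology operation, J. Amer. Math. Soc. 19 (2006).
\bibitem[Se]{Sen} A. Senger, Obstruction theory and the level $n$ elliptic
genus, arXiv:2203.13743.
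\bibitem[St]{Sta} N. Stapleton, Transchromatic generalized character maps,
Algebr. Geom. Topol. 13 (2013).
\bibitem[Wi]{Wil} W.~S. Wilson, The $\Omega$-spectrum for Brown--Peterson
cohomology I, Comment. Math. Helv. 48 (1973); II, Amer. J. Math. 97 (1975).
\bibitem[Zh]{Zhu} Y. Zhu, Norm coherence for descent of level structures on
formal deformations, J. Pure Appl. Algebra 224 (2020).
\end{thebibliography}

\end{document}
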